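\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\parskip \smallskipamount

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cX}{\mathcal{X}}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}
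\title{Exact exponents for the $\gamma$-LQG metric and bounds on its dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $\gamma\in(0,2)$ we compute two exact scaling exponents for the $\gamma$-Liouville quantum gravity geodesic from a bulk point to a free boundary, one for each of the dual SLE parameters $\gamma^2$ and $16/\gamma^2$. We deduce that the Hausdorff dimension of $\gamma$-LQG satisfies $d_\gamma\le\frac35(4+\gamma^2)$ for $\gamma\le\sqrt{8/3}$, and the reverse inequality for $\gamma\ge\sqrt{8/3}$. Together with a second bound for small $\gamma$, this improves the known range of $d_\gamma$ for every $\gamma\neq\sqrt{8/3}$, and it shows that the critical point of Liouville first passage percolation is at most $5/12$. The same exponents give $d_{\sqrt{8/3}}=4$ directly from the Gaussian free field, with no use of planar maps or the Brownian map.
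\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}
For $\gamma\in(0,2)$, a $\gamma$-\emph{Liouville quantum gravity} (LQG) surface is a planar domain with the formal Riemannian tensor $e^{\gamma h}|dz|^2$, where $h$ is a version of the Gaussian free field (GFF). Its distance function was constructed in \cite{DDDF,GMa}.

\textbf{Liouville first passage percolation.} Mollify $h$ at scale $\eps$ to get $h^*_\eps$, and weight Euclidean lengths by $e^{\xi h_\eps^*}$ for some $\xi>0$. In the resulting metric, called LFPP, macroscopic distances have order $\eps^{1-\xi Q(\xi)+o(1)}$, where $Q$ is continuous and non-increasing \cite{DGt}. Let $\xi_c$ be the unique solution of $Q(\xi_c)=2$. For $\xi<\xi_c$, rescaled LFPP converges to the $\gamma$-LQG metric $D_h$, with
\begin{equation}\label{eq:par}
\xi=\frac{\gamma}{d_\gamma},\qquad Q(\xi)=Q:=\frac2\gamma+\frac\gamma2 .
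\end{equation}
Here $d_\gamma\ge2$ is the Hausdorff dimension of $D_h$ \cite{DGd,GPk}. The value $\xi_c$ corresponds to $\gamma=2$, and we put $d_2=2/\xi_c=\lim_{\gamma\uparrow2}d_\gamma$.

\textbf{Dependence on the parameter.} Kavvadias \cite{Kav} proved that the normalized subcritical metrics converge to the critical metric of \cite{DGu} as $\gamma\uparrow2$. With his earlier work, this joins the Euclidean metric to the critical one by a continuous family. The quantitative description of this family is largely missing. In particular $d_\gamma$ and $\xi_c$ are unknown, and finding them is a central open problem of the subject \cite{DDG}.

\textbf{Known results on the dimension.} The only known value is $d_{\sqrt{8/3}}=4$. It has been obtained from the volume growth of uniform triangulations \cite{An,DGd} and from the identification of $\sqrt{8/3}$-LQG with the Brownian map \cite{MS1,MS2}. Ding and Gwynne \cite{DGd} and Gwynne and Pfeffer \cite{GPb} transported this value to other $\gamma$ by comparing LFPP for different $\xi$. With
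\[
\mathsf P(\gamma)=\frac{4+\gamma^2+\sqrt{16+2\gamma^2+\gamma^4}}{3},\qquad
\mathsf R(\gamma)=\frac{12+3\gamma^2+(3\sqrt{10}-\sqrt6)\gamma}{4+\sqrt{15}},
\]
their bounds read
\begin{equation}\label{eq:old}
\begin{aligned}
\mathsf R(\gamma)&\le d_\gamma\le\min\{\mathsf P(\gamma),\,2+\gamma^2/2+\sqrt2\gamma\} &&\text{for }\gamma\le\sqrt{8/3},\\
\mathsf P(\gamma)&\le d_\gamma\le \mathsf R(\gamma)&&\text{for }\gamma\ge\sqrt{8/3}.
\end{aligned}
\end{equation}
For small $\gamma$, better lower bounds are due to Ang \cite{Ang} and to Ding and Goswami \cite{DGo}. Recently Cardoso-Perell\'o and Contreras-Hip \cite{CC} improved the bounds involving $\mathsf R$ by a non-explicit amount.

\subsection{Main results}
Our first theorem improves the other two bounds in \eqref{eq:old}, by explicit amounts.

\begin{theorem}\label{thm:dim}
Let $\gamma\in(0,2)$.
\begin{enumerate}[(a)]
\item If $\gamma<\sqrt{8/3}$, then
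$\displaystyle d_\gamma\le\min\Big\{\frac35(4+\gamma^2),\ \frac{8(2+\gamma)^2}{16+8\gamma-\gamma^2}\Big\}$.
\item If $\gamma=\sqrt{8/3}$, then $d_\gamma=4$.
\item If $\gamma>\sqrt{8/3}$, then $\displaystyle d_\gamma\ge\frac35(4+\gamma^2)$.
\end{enumerate}
\end{theorem}

The value in (b) is not new, but here it is a conclusion rather than an input. Our argument uses only the properties of the metric listed in Section~\ref{sec:metric}, which hold for all $\gamma$. To our knowledge, it is the first derivation of (b) that passes through neither planar maps nor the Brownian map.

\begin{corollary}\label{cor:crit}
We have $\xi Q(\xi)\ge5/6$ for $\xi\in(0,1/\sqrt6]$ and $\xi Q(\xi)\le5/6$ for $\xi\in[1/\sqrt6,\xi_c]$. In particular, $\xi_c\le 5/12$ and $d_2\ge 24/5$.
\end{corollary}

The improvement over \eqref{eq:old} is strict for every $\gamma\ne\sqrt{8/3}$. Indeed, $\mathsf P(\gamma)$ is the larger root of $3d^2-2(4+\gamma^2)d+2\gamma^2$, and at $d=\frac35(4+\gamma^2)$ this polynomial equals $\frac1{25}(3\gamma^2-8)(6-\gamma^2)$. Also, the second expression in (a) is at most $2+\gamma+\gamma^2/4$. The table gives the ranges of $d_\gamma$ for some familiar models.

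\begin{center}
\begin{tabular}{cl|cc}
$\gamma$ & model & from \eqref{eq:old} & with Theorem~\ref{thm:dim}\\ \hline
$1$ & Schnyder woods & $[2.799,\,3.120]$ & $[2.799,\,3]$\\
$\sqrt{4/3}$ & bipolar orientations & $[3.064,\,3.285]$ & $[3.064,\,3.2]$\\
$\sqrt2$ & spanning trees & $[3.550,\,3.633]$ & $[3.550,\,3.6]$\\
$\sqrt3$ & Ising model & $[4.189,\,4.216]$ & $[4.2,\,4.216]$\\
$2$ & critical LQG & $[4.774,\,4.837]$ & $[4.8,\,4.837]$
\end{tabular}
\end{center}

Theorem~\ref{thm:dim} comes from a pair of exact relations that hold for all $\gamma$. Let $h$ be the free boundary GFF on the unit disk $\DD$, with average zero on $\partial\DD$. Put
\[
U=D_h(0,\partial\DD),\qquad \cX=\{x\in\partial\DD: D_h(0,x)=U\}.
\]
For $x\in\partial\DD$, let $X_\eps(x)$ be the average of $h$ on the circle of radius $\eps$ about $(1-2\eps)x$, and put
\[
\ell_\eps(x)=\eps^{\xi Q}e^{\xi X_\eps(x)} .
\]
This is the natural unit of LQG length at $x$ on the Euclidean scale $\eps$.

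\begin{theorem}\label{thm:exact}
Let $\gamma\in(0,2)$, let $x_*$ be any measurable choice of a point of $\cX$, and let $L_\eps=\ell_\eps(x_*)/U$. Then, as $\eps\to0$,
\begin{align}
\EE\big[U^{Q/\xi}\,L_\eps^{\,1-d_\gamma/4}\big]&=\eps^{\frac12-\frac{3\gamma^2}{16}+o(1)},\label{eq:ex1}\\
\EE\big[U^{Q/\xi}\,L_\eps^{\,1-d_\gamma/\gamma^2}\big]&=\eps^{\frac12-\frac{3}{\gamma^2}+o(1)}.\label{eq:ex2}
\end{align}
\end{theorem}

The factor $U^{Q/\xi}$ is an integrable change of measure that does not depend on $\eps$. The exponents on the right are $-\frac{6-\kappa}{2\kappa}$ for $\kappa=16/\gamma^2$ and $\kappa=\gamma^2$. They are the negatives of the two boundary conformal weights of SLE. The first vanishes exactly when $\kappa=6$, and this forces the power $1-d_\gamma/4$ to vanish too.

We do not determine $d_\gamma$ for $\gamma\ne\sqrt{8/3}$, and we do not improve the bounds involving $\mathsf R$. Theorem~\ref{thm:exact} gives two points on the graph of a convex function, and convexity yields only one of the two inequalities that one would like.

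\subsection{Basic notation}
We write $B_r(z)$ for the open Euclidean ball, $\mathbb A_{r,r'}(z)$ for the open annulus, and $h_r(z)$ for the average of $h$ on $\partial B_r(z)$. The distance \emph{around} an annulus is the infimum of the lengths of circuits in it that separate its two boundary circles. The distance \emph{across} it is the distance between these circles. Constants $c,C>0$ may change from line to line, and they never depend on $\eps$.

\subsection{Outline}
Fix $\kappa\in\{\gamma^2,16/\gamma^2\}$ and put $b=1/\sqrt\kappa$. Add $2b\log|z-1|$ to $h$, and grow an independent radial SLE$_\kappa$ from $1$ towards $0$. We compute in two ways how much closer to the origin the boundary comes in a short time $t=\eps^2$.

\textbf{First key estimate.} Cutting along the curve preserves the law of the surface, up to the additive constant of the field. So one particular moment of the distance from $0$ to the boundary decays exactly exponentially in $t$ (Proposition~\ref{prop:zip}). Its decrease up to time $\eps^2$ therefore has order $\eps^2$.

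\textbf{Second key estimate.} The curve has size about $\eps$, so it matters only when $1$ is close to being the nearest boundary point. In that case it shortens the distance by about $\ell_\eps(1)$. The logarithmic singularity acts as a weight of about $\eps^{b^2}e^{-bX_\eps(1)}$, and rotation invariance contributes a factor $\eps$. Hence the decrease is about
\[
\eps^{1+b^2+bQ}\ \EE\big[U^{Q/\xi}L_\eps^{1-b/\xi}\big]
\]
(Propositions~\ref{prop:up} and~\ref{prop:low}).

\textbf{Conclusion of the proof.} Comparing the two estimates gives Theorem~\ref{thm:exact}. Both values of $\kappa$ give moments of the \emph{same} random variable under the \emph{same} measure, so Jensen's inequality relates them. This gives Theorem~\ref{thm:dim}.

\textbf{Related ideas.} The invariance behind the first estimate is Sheffield's reverse SLE/GFF coupling \cite{She}. Its radial form is due to Miller and Sheffield \cite{QLE}; see \cite{Angz} for a treatment that keeps track of the additive constant. We include a proof of the version we need. The paper \cite{QLE} also relates stationary growth to Watabiki's prediction \cite{Wat} for $d_\gamma$, by a heuristic argument. Using the two dual boundary insertions together recalls the use of dual degenerate fields in the proof of the DOZZ formula \cite{KRV}. What we add is the observation that monotonicity of the distance to the boundary turns each of the two couplings into an exact exponent for geodesics.

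\section{Preliminaries}

\subsection{Free boundary Gaussian free field}\label{sec:gff}
Throughout, $h$ is the centered Gaussian distribution on $\DD$ with covariance
\[
G(z,w)=-\log|z-w|-\log|1-z\bar w| .
\]
Its law is rotation invariant. We can write $h=h^{\CC}|_{\DD}+\mathfrak g$, where $h^\CC$ is a whole-plane GFF with $h^\CC_1(0)=0$ and $\mathfrak g$ is an independent Gaussian harmonic function with covariance $-\log|1-z\bar w|$.

Let $(f,g)_\nabla=\frac1{2\pi}\int_\DD\nabla f\cdot\nabla g$. For a Lipschitz function $f$ on $\overline\DD$, let $\langle f\rangle$ be its mean on $\partial\DD$. The variable $(h,f)_\nabla$ is centered Gaussian with variance $\|f\|_\nabla^2$, and its covariance with $h(z)$ is $f(z)-\langle f\rangle$. By the Cameron--Martin theorem, weighting by $\exp((h,f)_\nabla-\frac12\|f\|_\nabla^2)$ turns the law of $h$ into that of $h+f-\langle f\rangle$.

The formula for $G$ gives $\Var X_\eps(x)=2\log\eps^{-1}+O(1)$ and $\Var(X_\eps(x)-X_\eps(x'))\le C|x-x'|/\eps$. By the Dudley and Borell--TIS inequalities, the oscillation of $X_\eps$ on an arc of length $\eps$ has a Gaussian tail, uniformly in $\eps$. Summing over $O(\eps^{-1})$ arcs and using H\"older's inequality, we get
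\begin{equation}\label{eq:sup}
\EE\Big[\sup_{x\in\partial\DD}e^{uX_\eps(x)}\Big]\le\eps^{-1-u^2-o(1)}\qquad\text{for each }u\in\RR .
\end{equation}

We will use the functions
\[
S(z)=2\log|z-1|,\qquad S_\eps(z)=2\log\max\{|z-1|,\eps\}.
\]
We have $\langle S_\eps\rangle=O(1)$ and $\|S_\eps\|_\nabla^2=2\log\eps^{-1}+O(1)$. The covariance of $(h,S_\eps)_\nabla$ with $X_\eps(1)$ is $-2\log\eps^{-1}+O(1)$. Therefore
\begin{equation}\label{eq:SX}
\Var\big((h,S_\eps)_\nabla+X_\eps(1)\big)=O(1).
\end{equation}

\subsection{LQG metrics}\label{sec:metric}
Fix $\gamma\in(0,2)$, with $\xi$ and $Q$ as in \eqref{eq:par}. Besides $d_\gamma\ge2$, we use the following three results.
\begin{enumerate}[(A)]
\item \textbf{Axioms and conformal covariance} \cite{GMa,GMb}. Let $g$ be a GFF plus a continuous function on a domain $O$. Then $D_g$ is a length metric on $O$ that induces the Euclidean topology, and it is a measurable function of $g$. Its internal metric on an open subset $O'$ is $D_{g|_{O'}}$. Adding a continuous function $f$ to $g$ multiplies the length element by $e^{\xi f}$. For each conformal map $\phi$ onto $O$, almost surely $D_{g\circ\phi+Q\log|\phi'|}(z,w)=D_g(\phi(z),\phi(w))$ for all $z,w$.
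\item \textbf{Moments} \cite[Proposition 3.1]{DFGPS}. Fix $a>1$, and divide the $D_{h^\CC}$-distances around and across $\mathbb A_{r,ar}(z)$ by $r^{\xi Q}e^{\xi h^\CC_r(z)}$. The resulting variables have all positive and negative moments, bounded uniformly in $z$ and $r$. (For circuits, concatenate finitely many crossings.)
\item \textbf{Boundary behavior} \cite{HM}. For the free boundary GFF on the upper half-plane $\HH$, the metric extends continuously to a metric on $\overline\HH$ that induces the Euclidean topology. By (A), the same holds for $D_h$ on $\overline\DD$.
\end{enumerate}
By (C), $(\overline\DD,D_h)$ is a compact length space. So $\cX$ is non-empty and compact, and geodesics exist.

For a field $g$ on $\DD$ and a domain $O\subseteq\DD$ containing $0$, let
\[
\rad(g,O)=\sup\big\{D_{g|_O}(0,O\setminus J): J\subset O\text{ compact}\big\}.
\]
This quantity depends only on $g|_O$. It is non-decreasing in $g$ and in $O$, and it is invariant under the coordinate changes in (A) that fix $0$. By (C), $\rad(h,O)=D_h(0,\partial O)$.

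\subsection{Radial SLE}\label{sec:sle}
Let $\eta$ be a radial SLE$_\kappa$ in $\DD$ from $1$ to $0$, parametrized by capacity and independent of $h$. Let $\cK_t$ be its hull at time $t$, and let $O_t=\DD\setminus\cK_t$. Let $f_t:\DD\to O_t$ be the conformal map with $f_t(0)=0$ and $f_t(1)=\eta(t)$. Put
\[
\Psi(z)=\frac{1+z}{1-z},\qquad \psi(z)=i\,\frac{1-z}{1+z}.
\]
Thus $\psi$ maps $\DD$ onto $\HH$ and $1$ to $0$. For small $r$, define
\[
H_r=\{z\in\overline\DD:|\psi(z)|\le r\},\qquad \Gamma_r=\{z\in\overline\DD:|\psi(z)|=r\}.
\]
Note that $\overline{B_r(1)}\cap\overline\DD\subseteq H_r\subseteq \overline{B_{2r}(1)}$. We need three standard facts.
\begin{enumerate}[(S1)]
\item For fixed $t$, reversing time in the Loewner equation shows that $f_t$ has the law of the time-$t$ solution of the Stratonovich equation
\begin{equation}\label{eq:rev}
df_t=-f_t\Psi(f_t)\,dt+i\sqrt\kappa\,f_t\circ d\beta_t,\qquad f_0(z)=z,
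\end{equation}
where $\beta$ is a standard Brownian motion. See \cite{QLE}.
\item For small $r$ and $t\le cr^2$, we have $\PP[\cK_t\not\subseteq B_r(1)]\le Ce^{-cr^2/t}$. If $\cK_t\subseteq H_r$, then $t\le Cr^2$. See \cite[Chapters 3 and 4]{Law}.
\item For each $\delta>0$ there is $c>0$ with the following property. For all small $r$ and all $z\in\Gamma_r$, the curve $\eta$ visits $\{w:|\psi(w)-\psi(z)|\le\delta r\}$ before leaving $H_{2r}$ with probability at least $c$.
\end{enumerate}
To see (S3), stop $r^{-1}\psi(\eta)$ when it leaves $B_2(0)$. By \cite{SW} and Girsanov's theorem, its law converges in total variation as $r\to0$ to that of chordal SLE$_\kappa$ stopped in the same way. The latter visits any given ball in $\HH\cap B_2(0)$ with positive probability \cite[Lemma 2.3]{MW}, and finitely many balls suffice.

\section{Proof of the main results}

Fix $\gamma\in(0,2)$ and $\kappa\in\{\gamma^2,16/\gamma^2\}$, and set
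\begin{equation}\label{eq:not}
b=\frac1{\sqrt\kappa},\qquad m=\frac{Q+b}{\xi},\qquad s=1-\frac b\xi,\qquad \sigma=b^2+bQ .
\end{equation}
For both choices of $\kappa$ we have $Q=2b+\frac1{2b}$. It follows that
\[
\sigma=\frac12+\frac3\kappa,\qquad 1<m<\frac{2Q}\xi,\qquad m-1=\frac Q\xi-s .
\]
The two statements of Theorem~\ref{thm:exact} can therefore be written together as
\begin{equation}\label{eq:goal}
\EE\big[U^{m-1}\ell_\eps(x_*)^s\big]=\eps^{1-\sigma+o(1)} .
\end{equation}

\subsection{Moments of the distance to the boundary}

\begin{lemma}\label{lem:mom}
We have $\EE[U^u]<\infty$ for every real $u<2Q/\xi$.
\end{lemma}

\begin{proof}
The variable $U$ is at least the distance across $\mathbb A_{1/4,1/2}(0)$. This has all negative moments, by (A), (B) and the decomposition $h=h^\CC+\mathfrak g$. It remains to treat $1\le u<2Q/\xi$. Fix $u'\in(u,2Q/\xi)$.

Let $x\in\{1,-1\}$. Define points $(z_k)_{k\in\ZZ}$ on the segment from $0$ to $x$ by
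\[
z_0=x/2,\qquad z_{k+1}=z_k+r_kx,\qquad r_k=\tfrac1{10}\min\{|z_k|,1-|z_k|\}.
\]
The radii $r_k$ decay geometrically as $|k|\to\infty$. Let $T_k(x)$ be the $D_h$-distance around $\mathbb A_{r_k,1.01r_k}(z_k)$. Circuits in consecutive annuli must intersect, and the annuli accumulate at $0$ and at $x$. Hence
\[
D_h(0,x)\le I(x)+J(x),\qquad I(x)=\sum_{k\le0}T_k(x),\quad J(x)=\sum_{k>0}T_k(x).
\]
The oscillation of $\mathfrak g$ on $B_{2r_k}(z_k)$ has a Gaussian tail, uniformly in $k$. So (A) and (B) give $T_k(x)=N_k\,r_k^{\xi Q}e^{\xi h_{r_k}(z_k)}$, where every positive moment of $N_k$ is bounded in $k$.

For $k\le0$ we have $\Var h_{r_k}(z_k)=\log r_k^{-1}+O(1)$. H\"older's inequality gives $\|T_k(x)\|_u\le Cr_k^{\xi(Q-u'\xi/2)}$, so $I(x)\in L^u$.

For $k>0$ the variance is $2\log r_k^{-1}+O(1)$, and the covariance of a circle average on the segment to $1$ with one on the segment to $-1$ is bounded. Hence, for $j,k>0$,
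\[
\big\|\sqrt{T_j(1)T_k(-1)}\big\|_u\le C(r_jr_k)^{\frac\xi2(Q-u'\xi/2)} .
\]
This is summable in $j$ and $k$, so $\sqrt{J(1)J(-1)}\in L^u$. Finally, $U\le I(1)+I(-1)+\sqrt{J(1)J(-1)}$.
\end{proof}

\subsection{The distance to an SLE hull}

\begin{proposition}\label{prop:zip}
Let $h^b=h+bS$ and $\omega=(Q^2-b^2)/2>0$. For every $t>0$,
\[
\EE\big[\rad(h^b,O_t)^m\big]=e^{-\omega t}\,\EE\big[\rad(h^b,\DD)^m\big]\in(0,\infty).
\]
\end{proposition}

\begin{proof}
The right side is positive and finite by Lemma~\ref{lem:mom}, because $S$ is bounded above. Put $p=Q+b$ and $\widetilde h=h^b\circ f_t+Q\log|f_t'|$. By (A), $\rad(h^b,O_t)=\rad(\widetilde h,\DD)$.

\emph{Step 1. Exponential moments.} Let $\rho\in C_0^\infty(\DD)$ satisfy $\int\rho=p$. We claim that
\begin{equation}\label{eq:lap}
\EE\big[e^{(\widetilde h,\rho)}\big]=e^{-\omega t}\,\EE\big[e^{(h^b,\rho)}\big].
\end{equation}
Given $f_t$, the variable $(\widetilde h,\rho)$ is Gaussian. So the left side of \eqref{eq:lap} equals $\EE[M_t]$, where
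\[
\log M_t=\int\mu_t(z)\rho(z)\,dz+\frac12\iint G(f_t(z),f_t(w))\rho(z)\rho(w)\,dz\,dw
\]
and $\mu_t=2b\log|1-f_t|+Q\log|f_t'|$. By (S1), we may let $f_t$ solve \eqref{eq:rev}.

Write $\Psi_z=\Psi(f_t(z))$. Since $z\Psi'(z)=\frac12(\Psi(z)^2-1)$, It\^o's formula gives
\begin{align*}
d\log(1-f_t(z))&=\Big(\frac{\Psi_z^2-\Psi_z}2+\frac\kappa8(\Psi_z^2-1)\Big)dt+i\sqrt\kappa\,\frac{1-\Psi_z}2\,d\beta_t,\\
d\log f_t'(z)&=-\Big(\Psi_z+\frac{\Psi_z^2-1}2\Big)dt+i\sqrt\kappa\,d\beta_t .
\end{align*}
The terms in $\Psi_z^2$ cancel in $d\mu_t$, because $Q/2=b+\frac1{4b}$. We are left with
\[
d\mu_t(z)=(b-p\re\Psi_z)\,dt+\im\Psi_z\,d\beta_t .
\]
The Brownian term in \eqref{eq:rev} is a rotation, so it does not affect the covariance. The drift gives
\begin{align*}
-\partial_t\log|f_t(z)-f_t(w)|&=-1+\tfrac12\re\big[(1+\Psi_z)(1+\Psi_w)\big],\\
-\partial_t\log|1-f_t(z)\overline{f_t(w)}|&=-\tfrac12\re\big[(\Psi_z-1)(\overline{\Psi_w}-1)\big].
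\end{align*}
Adding these,
\[
\partial_tG(f_t(z),f_t(w))=-1+\re\Psi_z+\re\Psi_w-\im\Psi_z\,\im\Psi_w .
\]
Let $A_t=\int\im\Psi_z\,\rho(z)\,dz$. Since $\int\rho=p$, the terms containing $\re\Psi$ cancel, and
\[
d\log M_t=(bp-p^2/2)\,dt+A_t\,d\beta_t-\tfrac12A_t^2\,dt .
\]
Now $bp-p^2/2=-\omega$. Also $A_t$ is bounded, because $|f_t(z)|\le|z|$ and $\rho$ has compact support. So $e^{\omega t}M_t$ is a martingale, which proves \eqref{eq:lap}.

\emph{Step 2. Homogeneous functionals.} Fix $\rho_0\in C_0^\infty(\DD)$ with $\int\rho_0=1$. Consider two finite measures on distributions:
\begin{itemize}
\item the law of $\widetilde h-(\widetilde h,\rho_0)$, weighted by $e^{p(\widetilde h,\rho_0)}$;
\item the law of $h^b-(h^b,\rho_0)$, weighted by $e^{-\omega t+p(h^b,\rho_0)}$.
\end{itemize}
For $\chi\in C^\infty_0(\DD)$, apply \eqref{eq:lap} with $\rho=\chi+(p-\int\chi)\rho_0$. This shows that the two measures have the same finite Laplace functional, so they coincide. Hence $\EE[F(\widetilde h)]=e^{-\omega t}\EE[F(h^b)]$ for every measurable $F\ge0$ with $F(g+a)=e^{pa}F(g)$ for all $a\in\RR$. Since $m\xi=p$, we may take $F(g)=\rad(g,\DD)^m$.
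\end{proof}

We now replace most of the singularity of $h^b$ by a weight. Let $\cB=\overline{B_\eps(1)}\cap\overline\DD$ and
\[
Z=\exp\Big(b(h,S_\eps)_\nabla-\frac{b^2}2\|S_\eps\|^2_\nabla\Big),\qquad g=h+b(S-S_\eps).
\]
Define
\[
V=\rad(g,\DD),\qquad V_t=\rad(g,O_t),\qquad W=D_h(0,\partial\DD\cup\cB).
\]
Under the measure $Z\,d\PP$, the field $g$ has the law of $h^b-b\langle S_\eps\rangle$. So Proposition~\ref{prop:zip} gives
\begin{equation}\label{eq:key}
ct\le\EE\big[Z\,(V^m-V_t^m)\big]\le Ct\qquad\text{for all }t\in(0,1],\ \eps\in(0,1/10).
\end{equation}
We have $g\le h$, with equality outside $\cB$. The properties of $\rad$ then give
\begin{equation}\label{eq:order}
W\le V\le U,\qquad V_t\le \min\{V,\,D_h(0,\partial O_t)\},\qquad V_t\ge W\ \text{ if }\cK_t\subseteq\cB .
\end{equation}

\subsection{Finding a regular scale}
The next lemma provides a half-annulus around $\cB$ in which the metric is well behaved.

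\begin{lemma}\label{lem:good}
Fix $\theta\in(0,1/10)$ and $N>1$. There are constants $K_1,K_2\ge1$ and $\delta\in(0,1/10)$ such that, for all small $\eps$, there is an event $E$ determined by $h$ with $\PP[E^c]\le\eps^N$ on which the following holds. There are $r\in e^{-5\NN}\cap[4\eps,\eps^{1-\theta}]$ and $\lambda>0$, both measurable functions of $h$, such that:
\begin{enumerate}[(i)]
\item $D_h(\Gamma_{r/2},\Gamma_r)\ge\lambda/K_1$ and $D_h(\Gamma_r,\Gamma_{2r})\ge\lambda/K_1$;
\item $D_h(z,w)\le\lambda/(4K_1)$ whenever $z\in\Gamma_r$ and $|\psi(z)-\psi(w)|\le2\delta r$;
\item each point of $\Gamma_{(1-2\delta)r}$ is joined to $\partial\DD$ by a path in $H_{(1-\delta)r}$ of $D_h$-length at most $K_2\lambda$;
\item for all $x\in\partial\DD\cap H_{2r}$, both $|\log(\lambda/\ell_\eps(x))|$ and $|(h,S_\eps)_\nabla+X_\eps(x)|$ are at most $\theta\log\eps^{-1}$.
\end{enumerate}
\end{lemma}

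\begin{proof}
Modulo an additive constant, $h'=h\circ\psi^{-1}$ is a free boundary GFF on $\HH$. Let $Y(\tau)$ be its average on the semicircle of radius $e^{-\tau}$ about $0$. For $r=e^{-\tau}$, put $\lambda_r=(2r)^{\xi Q}e^{\xi Y(\tau)}$. Let $\zeta\in(0,\theta)$ be a small constant, and let $\mathcal R=e^{-5\NN}\cap[4\eps,\eps^{1-\zeta}]$.

\emph{Step 1. Condition (iv).} On $H_{4\eps^{1-\zeta}}$ we have $G(z,w)\ge2(1-\zeta)\log\eps^{-1}-C$. Each of the averages $X_\eps(x)$ and $Y(\log r^{-1})$, for $r\in\mathcal R$, has variance at most $2\log\eps^{-1}+C$. So for $x\in\partial\DD\cap H_{2\eps^{1-\zeta}}$, the difference of any two of these averages has variance at most $4\zeta\log\eps^{-1}+C$.

Combine this with \eqref{eq:SX}, with the oscillation bound of Section~\ref{sec:gff}, and with a union bound over $\mathcal R$ and over $O(\eps^{-1})$ arcs. If $\zeta$ is small enough in terms of $\theta$ and $N$, we find that (iv) holds with $\lambda=\lambda_r$ for \emph{all} $r\in\mathcal R$, except with probability $\eps^N/2$. We fix such a $\zeta$.

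\emph{Step 2. A single scale.} For $r=e^{-\tau}$, consider the internal metric of $D_{h'}$ on $\HH\cap\mathbb A_{r/4,4r}(0)$, divided by $r^{\xi Q}e^{\xi Y(\tau)}$ and rescaled in space by $1/r$. By (A), this is a metric $\mathfrak d$ on $\HH\cap\mathbb A_{1/4,4}(0)$ whose law does not depend on $\tau$. Call $\tau$ \emph{good} if:
\begin{itemize}
\item every path crossing $\HH\cap\mathbb A_{1/2,1}(0)$ or $\HH\cap\mathbb A_{1,2}(0)$ has $\mathfrak d$-length at least $2/K_1$;
\item $\mathfrak d(z,w)\le1/(8K_1)$ whenever $|z|=1$ and $|z-w|\le2\delta$;
\item every point with $|z|=1-2\delta$ is joined to $\RR$ by a path in $\mathbb A_{1/4,1-\delta}(0)$ of $\mathfrak d$-length at most $K_2/2$.
\end{itemize}

By (C), disjoint closed semicircles are at positive distance. Moreover, points of a closed semicircle are joined to nearby points by short paths that stay nearby, uniformly along the semicircle. So we can make $q=\PP[\tau\text{ is not good}]$ as small as we like, by choosing first $K_1$ large, then $\delta$ small, and then $K_2$ large.

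By (A), $\psi$ carries $D_h$ to the metric obtained from $D_{h'}$ by multiplying the length element by $|(\psi^{-1})'|^{\xi Q}$. This factor tends to $2^{\xi Q}$ at the origin. Hence, for large $\tau$, if $\tau$ is good then (i)--(iii) hold with $r=e^{-\tau}$ and $\lambda=\lambda_r$.

\emph{Step 3. Many scales.} Expanding the covariance in a cosine series gives
\[
h'(e^{-\tau+i\vartheta})=Y(\tau)+\sum_{n\ge1}\sqrt{2/n}\;\Theta_n(\tau)\cos(n\vartheta).
\]
Here $Y$ has independent increments. The $\Theta_n$ are stationary Ornstein--Uhlenbeck processes with covariance $e^{-n|\tau-\tau'|}$, independent of each other and of the increments of $Y$. The event $F_\tau$ that $\tau$ is not good is determined by $\Theta=(\Theta_n)_{n\ge1}$ and the increments of $Y$ on $[\tau-2,\tau+2]$.

Let $\mathcal P$ be the time-one transition operator of $\Theta$, and let
\[
\mathcal Tf(y)=\EE\big[\one_{F_\tau}f(\Theta(\tau+2))\,\big|\,\Theta(\tau-2)=y\big].
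\]
All norms below refer to the stationary law of $\Theta$. Since $e^{-2}\le1/3$, Nelson's hypercontractive inequality \cite{Nel} gives $\|\mathcal Pf\|_4\le\|f\|_2$. Jensen's and H\"older's inequalities give $\|\mathcal Tf\|_2\le q^{1/4}\|f\|_4$. By the Markov property,
\[
\PP[F_\tau\cap F_{\tau+5}\cap\dots\cap F_{\tau+5(n-1)}]\le\|(\mathcal T\mathcal P)^n1\|_2\le q^{n/4}.
\]
For small $\eps$ we have $\#\mathcal R\ge\frac\zeta6\log\eps^{-1}$. So if $q$ is small enough, some $r\in\mathcal R$ corresponds to a good scale, except with probability $\eps^N/2$. We take the largest such $r$ and put $\lambda=\lambda_r$.
\end{proof}

We record some consequences. Every path from $0$ to $\cB$ crosses from $\Gamma_r$ to $\Gamma_{r/2}$. Also, by (ii) and (iii), every point of $\Gamma_r$ is within distance $(K_2+1)\lambda$ of $\partial\DD$. So on $E$,
\begin{equation}\label{eq:geo}
D_h(0,\Gamma_r)\le D_h(0,\cB)-\lambda/K_1,\qquad U\le D_h(0,\Gamma_r)+(K_2+1)\lambda .
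\end{equation}
Next, $Z$ is within a constant factor of $\eps^{b^2}e^{b(h,S_\eps)_\nabla}$, and $\eps^{b^2}e^{-bX_\eps(x)}=\eps^\sigma\ell_\eps(x)^{s-1}$. So (iv) shows that on $E$,
\begin{equation}\label{eq:Zl}
\eps^{\sigma+C_0\theta}\,\ell_\eps(x)^s\le Z\lambda\le\eps^{\sigma-C_0\theta}\,\ell_\eps(x)^s\qquad\text{for all }x\in\partial\DD\cap H_{2r},
\end{equation}
where $C_0$ depends only on $\gamma$.

Finally, $U$ has a finite moment of some order greater than $m$, by Lemma~\ref{lem:mom}. Every positive moment of $Z$ and of $\sup_x\ell_\eps(x)^s$ grows at most polynomially in $1/\eps$, by \eqref{eq:sup}. So H\"older's inequality lets us fix $N$, depending only on $\gamma$, such that for small $\eps$,
\begin{equation}\label{eq:bad}
\EE\Big[\one_F\,(1+U^m)(1+Z)\big(1+\sup_x\ell_\eps(x)^s\big)\Big]\le\eps^3\qquad\text{whenever }\PP[F]\le2\eps^N .
\end{equation}
From now on we use Lemma~\ref{lem:good} with this $N$ and with a small fixed $\theta$. The constants $c$ and $C$ may depend on $\theta$.

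\subsection{Upper and lower bounds for the moments}
Let
\[
\Phi^+_\eps=\EE\Big[U^{m-1}\max_{x\in\cX}\ell_\eps(x)^s\Big],\qquad
\Phi^-_\eps=\EE\Big[U^{m-1}\min_{x\in\cX}\ell_\eps(x)^s\Big].
\]
The left side of \eqref{eq:goal} lies between these two quantities.

\begin{proposition}\label{prop:up}
We have $\Phi_\eps^+\le\eps^{1-\sigma-o(1)}$.
\end{proposition}

\begin{proof}
Let $t=\eps^{2-3\theta}$ and $A=\{\cX\cap\cB\neq\emptyset\}$. Condition on $h$, and suppose that $E\cap A$ occurs. Then $W=D_h(0,\cB)$. By \eqref{eq:geo},
\[
W\ge\lambda/K_1\qquad\text{and}\qquad U\le W+(K_2+1)\lambda\le CW .
\]

Let $z$ be a point of $\Gamma_r$ that is closest to $0$ for $D_h$. The curve $\eta$ is independent of $h$. So by (S3), with conditional probability at least $c$ it visits a point $w$ with $|\psi(w)-\psi(z)|\le\delta r$ before leaving $H_{2r}$. By (S2), this visit occurs before time $Cr^2\le t$. In that case, \eqref{eq:order}, \eqref{eq:geo} and (ii) give
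\[
V_t\le D_h(0,w)\le W-\frac{\lambda}{K_1}+\frac{\lambda}{4K_1}=W-\frac{3\lambda}{4K_1}.
\]
Since $V\ge W$ and $m\ge1$, it follows that
\[
V^m-V_t^m\ge W^{m-1}(W-V_t)\ge c\,U^{m-1}\lambda .
\]
We always have $V^m-V_t^m\ge0$. So \eqref{eq:key} and \eqref{eq:Zl} give
\[
C\eps^{2-3\theta}\ge\EE\big[\one_{E\cap A}\,Z\lambda\,U^{m-1}\big]\ge\eps^{\sigma+C_0\theta}\,\EE\Big[\one_{E\cap A}\,U^{m-1}\max_{x\in\cX\cap\cB}\ell_\eps(x)^s\Big].
\]
By \eqref{eq:bad}, removing $\one_E$ adds at most $\eps^3$ to the last expectation. The circle is covered by $O(\eps^{-1})$ rotated copies of $\cB$, so rotation invariance gives
\[
\Phi_\eps^+\le C\eps^{-1}\big(\eps^{2-\sigma-(C_0+3)\theta}+\eps^3\big).
\]
Since $\theta$ is arbitrary, the proposition follows.
\end{proof}

For the lower bound, we must turn a boundary point that is almost the nearest one into the nearest one. We do this by a shift of the field with bounded Dirichlet energy.

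\begin{proposition}\label{prop:low}
We have $\Phi_\eps^-\ge\eps^{1-\sigma+o(1)}$.
\end{proposition}

\begin{proof}
\emph{Step 1. Reduction to an event for $h$.} Let $t=\eps^{2+\theta}$ and $A'=\{D_h(0,\cB)<U\}$. By (S2), $\PP[\cK_t\not\subseteq\cB]\le\eps^N$ for small $\eps$. If $\cK_t\subseteq\cB$, then \eqref{eq:order} gives
\[
V^m-V_t^m\le U^m-W^m\le mU^{m-1}(U-W).
\]
The right side vanishes outside $A'$. On $E\cap A'$ we have $U-W\le(K_2+1)\lambda$, by \eqref{eq:geo}. Using \eqref{eq:key} and \eqref{eq:bad}, we obtain for small $\eps$ that
\begin{equation}\label{eq:low1}
c\,\eps^{2+\theta}\le\EE\big[\one_{E\cap A'}\,Z\lambda\,U^{m-1}\big].
\end{equation}

\emph{Step 2. Lowering the field.} Choose $a>0$ with $e^{-\xi a}K_2\le1/(4K_1)$. Let $\chi:[0,\infty]\to[-a,0]$ be a smooth function that equals $-a$ on $[0,1-\delta]$ and $0$ on $[1,\infty]$. For $\rho\in e^{-5\NN}$, put $\varphi_\rho=\chi(|\psi|/\rho)$. By conformal invariance, $\|\varphi_\rho\|_\nabla$ does not depend on $\rho$.

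Suppose that $E\cap A'$ occurs, and let $\widehat h=h+\varphi_r$. We claim that every $D_{\widehat h}$-geodesic from $0$ to $\partial\DD$ ends in $H_{2r}$.

We have $D_{\widehat h}\le D_h$, and lengths in $H_{(1-\delta)r}$ are multiplied by $e^{-\xi a}$. So (ii) and (iii) give
\begin{equation}\label{eq:trap}
D_{\widehat h}(z,\partial\DD)\le\frac{\lambda}{4K_1}+e^{-\xi a}K_2\lambda\le\frac\lambda{2K_1}\qquad\text{for all }z\in\Gamma_r .
\end{equation}
By \eqref{eq:geo} and the definition of $A'$, we have $D_h(0,\Gamma_r)<U-\lambda/K_1$. Hence $D_{\widehat h}(0,\partial\DD)<U$. A path from $0$ to $\partial\DD$ that avoids $H_r$ has the same length for both fields, and that length is at least $U$. So every $D_{\widehat h}$-geodesic from $0$ to $\partial\DD$ meets $\Gamma_r$. From then on, its remaining length is at most $\lambda/(2K_1)$, by \eqref{eq:trap}. Crossing from $\Gamma_r$ to $\Gamma_{2r}$ costs at least $\lambda/K_1$ by (i), since the two fields agree there. This proves the claim.

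\emph{Step 3. Undoing the shift.} Regard $U$, $\cX$ and $\ell_\eps$ as functionals of the field, and put
\[
F_\rho(h)=U^{m-1}\,\min_{x\in\cX}\ell_\eps(x)^s\;\one\{\cX\subseteq H_{2\rho}\}.
\]
Adding $\varphi_\rho$ to the field changes $U$ and each $\ell_\eps(x)$ by a factor between $e^{-\xi a}$ and $1$. So by Step 2 and \eqref{eq:Zl}, on $E\cap A'$ we have
\begin{equation}\label{eq:low2}
Z\lambda\,U^{m-1}\le C\eps^{\sigma-C_0\theta}\,F_r(h+\varphi_r).
\end{equation}

Fix a deterministic $\rho\in e^{-5\NN}\cap[4\eps,\eps^{1-\theta}]$. Since $|\langle\varphi_\rho\rangle|\le a$, the Cameron--Martin theorem gives
\[
\EE[F_\rho(h+\varphi_\rho)]\le C\,\EE\big[F_\rho(h)\,e^{(h,\varphi_\rho)_\nabla}\big].
\]
The Gaussian variable $(h,\varphi_\rho)_\nabla$ has bounded variance, so it exceeds $\theta\log\eps^{-1}$ with probability at most $\eps^N$. On that event, the Cauchy--Schwarz inequality cannot be applied to $U^{m-1}$ in general, so we use H\"older's inequality instead: $F_\rho(h)$ has a polynomially bounded moment of some order greater than $1$, and the event has superpolynomially small probability. Its contribution is therefore at most $\eps^3$ for small $\eps$.

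There are at least $c/\rho$ pairwise disjoint rotated copies of the arc $\partial\DD\cap H_{2\rho}$, and $\cX$ is contained in at most one of them. By rotation invariance, $\EE[F_\rho(h)]\le C\rho\,\Phi^-_\eps$. Altogether,
\[
\EE[F_\rho(h+\varphi_\rho)]\le C\eps^{1-2\theta}\,\Phi_\eps^-+C\eps^3 .
\]
The scale $r$ takes at most $\log\eps^{-1}$ values. Summing over them and using \eqref{eq:low1} and \eqref{eq:low2}, we get
\[
c\,\eps^{2+\theta}\le \eps^{\sigma-C_0\theta}\,(\log\eps^{-1})\,\big(\eps^{1-2\theta}\Phi_\eps^-+\eps^3\big).
\]
For small $\theta$, the term coming from $\eps^3$ is negligible compared with the left side. Letting $\theta\to0$ completes the proof.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:dim} and~\ref{thm:exact} and Corollary~\ref{cor:crit}}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
Propositions~\ref{prop:up} and~\ref{prop:low} give \eqref{eq:goal}. For $\kappa=16/\gamma^2$ we have $s=1-d_\gamma/4$, which gives \eqref{eq:ex1}. For $\kappa=\gamma^2$ we have $s=1-d_\gamma/\gamma^2$, which gives \eqref{eq:ex2}.
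\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dim}]
Write $d=d_\gamma$. Let $\widehat\EE$ denote expectation under the probability measure with density proportional to $U^{Q/\xi}$. By Lemma~\ref{lem:mom}, this density is in $L^{3/2}$. Theorem~\ref{thm:exact} says that $\widehat\EE[L_\eps^{s_j}]=\eps^{\phi_j+o(1)}$ for $j=1,2$, where
\[
s_1=\frac{4-d}4,\quad \phi_1=\frac{8-3\gamma^2}{16},\qquad\qquad
s_2=\frac{\gamma^2-d}{\gamma^2},\quad\phi_2=\frac{\gamma^2-6}{2\gamma^2}.
\]
Since $\gamma<2$, we have $s_2<s_1$ and $\phi_2<0$. Since $d\ge2$, we have $s_j\xi\le\xi-\gamma/4<1/2$.

\emph{Step 1. The numbers $s_j$ and $\phi_j$ have the same sign.} Let $X^*=\sup_x|X_\eps(x)|$. By Jensen's and H\"older's inequalities and \eqref{eq:sup},
\[
\exp\big(\widehat\EE[X^*]/3\big)\le C\,\EE\big[e^{X^*}\big]^{1/3}\le\eps^{-2/3-o(1)} .
\]
Also $\widehat\EE|\log U|<\infty$. Hence
\[
\xi(Q-2)-o(1)\le\frac{\widehat\EE[\log L_\eps]}{\log\eps}\le\xi(Q+2)+o(1).
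\]
Jensen's inequality $\widehat\EE[L_\eps^{s_j}]\ge\exp(s_j\widehat\EE[\log L_\eps])$ now gives
\begin{equation}\label{eq:jen}
\phi_j\le s_j\xi(Q-2)\ \text{ if }s_j<0,\qquad \phi_j\le s_j\xi(Q+2)\ \text{ if }s_j>0 .
\end{equation}
If $s_j>0$, then $U^{Q/\xi-s_j}\in L^2$ by Lemma~\ref{lem:mom}. The Cauchy--Schwarz inequality, the bound $2s_j\xi\le1$, and \eqref{eq:sup} with $u=1$ then give
\[
\widehat\EE[L_\eps^{s_j}]\le C\,\EE\Big[\sup_x\ell_\eps(x)^{1/\xi}\Big]^{s_j\xi}\le\eps^{s_j\xi(Q-2)-o(1)} .
\]
So $\phi_j\ge s_j\xi(Q-2)$ in this case. If $s_j=0$, then clearly $\phi_j=0$. Since $Q>2$, we conclude that $s_j$ and $\phi_j$ always have the same sign.

For $j=2$, this says that $d>\gamma^2$. For $j=1$, it says that $4-d$ has the sign of $8-3\gamma^2$. In particular, (b) holds.

\emph{Step 2. Comparing the two moments.} Suppose that $\gamma\ne\sqrt{8/3}$, so that $s_1\neq0$. The function $u\mapsto\widehat\EE[L_\eps^u]^{1/u}$ is non-decreasing on $\RR\setminus\{0\}$. Since $s_2<s_1$, we get $\phi_2/s_2\ge\phi_1/s_1$, that is,
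\[
\frac{6-\gamma^2}{2(d-\gamma^2)}\ge\frac{8-3\gamma^2}{4(4-d)} .
\]
A direct expansion gives
\[
2(6-\gamma^2)(4-d)-(8-3\gamma^2)(d-\gamma^2)=(4-\gamma^2)\big(3(4+\gamma^2)-5d\big).
\]
Therefore
\[
\frac{3(4+\gamma^2)-5d}{4-d}\ge0 .
\]
By Step 1, the denominator is positive for $\gamma<\sqrt{8/3}$ and negative for $\gamma>\sqrt{8/3}$. This proves (c) and the first bound in (a).

\emph{Step 3. The second bound in (a).} For $\gamma<\sqrt{8/3}$ we have $s_1>0$ and $s_1\xi=\gamma(1/d-1/4)$. Also $Q+2=(2+\gamma)^2/(2\gamma)$. So \eqref{eq:jen} reads
\[
\frac1d\ge\frac14+\frac{8-3\gamma^2}{8(2+\gamma)^2}=\frac{16+8\gamma-\gamma^2}{8(2+\gamma)^2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:crit}]
The map $\gamma\mapsto\gamma/d_\gamma$ is an increasing bijection from $(0,2)$ onto $(0,\xi_c)$ \cite{DGd,DGt}. By Theorem~\ref{thm:dim}(b), it sends $\sqrt{8/3}$ to $1/\sqrt6$. By \eqref{eq:par}, $\xi Q(\xi)=(4+\gamma^2)/(2d_\gamma)$. So Theorem~\ref{thm:dim} gives both inequalities for $\xi<\xi_c$. The continuity of $Q$ extends the second one to $\xi_c$, where it reads $2\xi_c\le5/6$. Finally, $d_2=2/\xi_c\ge24/5$.
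\end{proof}

\end{document}
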